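\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{D}[Th]{Definition}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{R}[Th]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}{\mathfrak{m}}

\title{Amenable Groups Generated by Unipotent Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a group generated by finitely many unipotent elements of an
algebra of characteristic zero is nilpotent or non-amenable, that a nil ring
with amenable adjoint group is locally nilpotent, and that an algebraic algebra
with amenable unit group is locally finite. In particular, nil algebras yield
no bi-orderable groups of intermediate growth in characteristic zero. Whether
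such groups exist at all remains open.
\end{abstract}

\section{Introduction.}

Throughout, $K$ is a field and $A$ is an associative unital $K$-algebra with
group of units $A^{\times}$. For a subgroup $H\subset A^{\times}$ we write
$K[H]$ for its linear span in $A$. A subspace $W\subset A$ is called
{\em $H$-proper} if it does not contain $H$.

\begin{D}\label{de1}
For a subgroup $H\subset A^{\times}$ put
$$
\eps(H)=\inf_{\mu}\ \sup_{W}\ \mu(H\cap W),
$$
where $\mu$ runs over the symmetric finitely supported probability measures on
$H$, and $W$ runs over the $H$-proper subspaces of $A$.
\end{D}

If $\eps(H)<1$, then $K[H]$ is finite-dimensional, since otherwise the support
of every $\mu$ spans an $H$-proper subspace. The basic result of the paper is
the following criterion.

\begin{Th}\label{te1}
Let $G\subset A^{\times}$ be generated by subgroups $H_{1},\dots,H_{d}$, and
suppose that $K[G]$ is infinite-dimensional.
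\begin{description}
\item[{\rm (a)}] If $\eps(H_{1})+\dots+\eps(H_{d})<1$, then $G$ is not
amenable.
\item[{\rm (b)}] If $\eps(H_{i})<1/2$ for every $i$, then $G$ has a finitely
generated subgroup of exponential growth.
\end{description}
\end{Th}

Lemma \ref{le2} below shows that $\eps(H)=0$ when $K[H]$ is finite-dimensional
and $H$ is irreducible in the Zariski topology. This gives a substitute for the
Tits alternative [T] in infinite dimension. Call $g\in A^{\times}$ {\em neat}
if it is algebraic over $K$ and the roots of its minimal polynomial generate a
torsion-free subgroup of $\overline{K}^{\times}$. Every {\em unipotent} element,
that is, every $g$ with $g-1$ nilpotent, is neat.

\begin{Th}\label{te2}
Suppose that $K$ has characteristic zero and that $G\subset A^{\times}$ is an
amenable group generated by neat elements $g_{1},\dots,g_{d}$. Then $K[G]$ is
finite-dimensional and $G$ is solvable. If the $g_{i}$ are unipotent, then the
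elements $g_{i}-1$ generate a nilpotent non-unital algebra, and $G$ is nilpotent.
\end{Th}

Grigorchuk [Gr] asked whether a finitely generated bi-orderable group can have
intermediate growth. The question is open already for residually torsion-free
nilpotent groups. Those that are not nilpotent grow at least like
$e^{\sqrt{n}}$, see [Gr], [LM]. Natural candidates are the groups
$\langle 1+x_{1},\dots,1+x_{d}\rangle$, where the $x_{i}$ generate an
infinite-dimensional positively graded nil algebra over $\Q$. These groups are
residually torsion-free nilpotent, and by Lenagan and Smoktunowicz [LS] the
algebra may have polynomial growth. By Theorem \ref{te2} all of them are
non-amenable, and so have exponential growth.

Golod [Go1] showed that the problems of Levitzki and Kurosh have negative
answers in general. Under an amenability assumption the answers are positive,
in every characteristic. Recall that the {\em adjoint group} of a nil ring $N$
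is the multiplicative group $1+N$.

\begin{Th}\label{te3}
\begin{description}
\item[{\rm (a)}] The adjoint group of a nil ring is amenable if and only if the
ring is locally nilpotent.
\item[{\rm (b)}] If $A$ is an algebraic algebra over any field and $A^{\times}$
is amenable, then every finitely generated subalgebra of $A$ is
finite-dimensional.
\item[{\rm (c)}] A division ring which is algebraic over its centre and has an
amenable multiplicative group is commutative.
\end{description}
\end{Th}

\begin{R}\label{re1}
{\rm (1) We do not settle Grigorchuk's question in general. Our method needs an
infinite-dimensional algebra in which the generators are algebraic and neat, and
we do not know how to produce one from an arbitrary bi-orderable group.\\
(2) The closest earlier result known to us is Ershov's theorem [E] that
Golod--Shafarevich groups have infinite quotients with property (T), and so are
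not amenable. The Golod--Shafarevich condition forces the associated graded
algebra to grow exponentially. Theorem \ref{te3}(a) assumes nothing about growth
or relations. It applies, for instance, to the algebras of [LS] and to the
finitely presented nil $\F_{2}$-algebra of [O].\\
(3) In Theorems \ref{te2} and \ref{te3}(a) amenability cannot be weakened to the
absence of non-abelian free subgroups. Indeed, over every field there is an
infinite-dimensional three-generated algebra all of whose two-generated
subalgebras are nilpotent [Go2]. For division rings Lichtman [Li] conjectured
that free subgroups do exist. This is known when the ring is finite-dimensional
over its centre [Gon] or the centre is uncountable [C]. Theorem \ref{te3}(c)
proves non-amenability for all noncommutative algebraic division rings.\\
(4) Both constants in Theorem \ref{te1} are sharp. The infinite dihedral group,
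viewed in its group algebra, is generated by two subgroups of order two, each
with $\eps=1/2$. The same example shows that ``neat'' cannot be replaced by
``algebraic'' in Theorem \ref{te2}.}
\end{R}

\section{Proof of Theorem 1.2.}

Suppose that $A$ is infinite-dimensional and is generated, as a unital algebra,
by a finite-dimensional subspace $V$. Put $A_{0}=K$ and $A_{j}=(K+V)^{j}$, where
a product of subspaces means the span of the products of their elements. Each
$A_{j}$ is finite-dimensional, and $A_{j}=A_{j-1}$ would imply $A=A_{j-1}$.
Hence
\begin{equation}\label{eq1}
A_{j}\neq A_{j-1}\qquad\text{for all } j\geq 1 .
\end{equation}
The degree defined by this filtration may have local maxima under right
multiplication. We remove them by a limiting procedure, a linear analogue of the
classical construction of Busemann functions.

\begin{Proposition}\label{pro1}
There are subspaces $W_{m}\subset A$, $m\in\Z$, with $W_{m}\subset W_{m+1}$ and
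$\bigcup_{m}W_{m}=A$, such that
\begin{description}
\item[{\rm (i)}] $W_{m}V\subset W_{m+1}$;
\item[{\rm (ii)}] if $u\in W_{m}\setminus W_{m-1}$, then $uV\not\subset W_{m}$;
\item[{\rm (iii)}] every $g\in A^{\times}$ lies in $W_{m}\setminus W_{m-1}$ for
a unique integer $m$, denoted by $\beta(g)$.
\end{description}
\end{Proposition}
{\bf Proof.} Define
$$
W_{m}=\{u\in A\ :\ uA_{j}\subset A_{m+j}\ \text{ for all sufficiently large } j\}.
$$
These subspaces increase with $m$. They exhaust $A$ because $A_{m}\subset W_{m}$
for $m\geq 0$. The identity $A_{1}A_{j}=A_{j+1}$ gives
$W_{m}A_{1}\subset W_{m+1}$, which proves (i).

Suppose that $u\in W_{m}$ and $uV\subset W_{m}$, so that $uA_{1}\subset W_{m}$.
Since $A_{1}$ is finite-dimensional, for all large $j$ we have
$$
uA_{j+1}=(uA_{1})A_{j}\subset A_{m+j}=A_{(m-1)+(j+1)} .
$$
Thus $u\in W_{m-1}$, which proves (ii).

By (\ref{eq1}), $1\notin W_{-1}$. Let $g$ be a unit and choose $r$ with
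$g^{-1}\in A_{r}$. If $g$ belonged to $W_{-r-1}$, then $1=gg^{-1}$ would belong
to $W_{-r-1}A_{r}\subset W_{-1}$. So there is a least $m$ with $g\in W_{m}$,
which proves (iii).\hfill $\Box$

\medskip
Let now $G\subset A^{\times}$ be an amenable group with a right-invariant mean
$\mean$. For a subgroup $H\subset G$ set
$$
L(H)=\{g\in G\ :\ gH\not\subset W_{\beta(g)}\}.
$$
Thus $g\in L(H)$ means that $\beta$ takes a value larger than $\beta(g)$
somewhere on the coset $gH$.

\begin{Lm}\label{le1}
$\mean(L(H))\leq\eps(H)$.
\end{Lm}
{\bf Proof.} We may assume that $\eps(H)<1$, so that $K[H]$ is
finite-dimensional. Take $\delta>\eps(H)$ and a measure $\mu$ as in Definition
\ref{de1} which gives mass at most $\delta$ to every $H$-proper subspace.

Fix $g\in G$. The finite-dimensional space $gK[H]$ lies in some $W_{m}$, so
$\beta$ attains a maximum $n$ on $gH$. For $h\in H$ we have $gh\in L(H)$ if and
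only if $\beta(gh)<n$, that is, if and only if $h\in g^{-1}W_{n-1}$. This
subspace is $H$-proper by the choice of $n$. Therefore
$$
\sum_{h\in H}\mu(h)\,{\bf 1}_{L(H)}(gh)\leq\delta\qquad\text{for all } g\in G .
$$
The sum is finite. Applying $\mean$ in the variable $g$ gives
$\mean(L(H))\leq\delta$.\hfill $\Box$

\medskip
We turn to Theorem \ref{te1}. In both parts each $K[H_{i}]$ is
finite-dimensional. Replace $A$ by $K[G]$ and take
$V=K[H_{1}]+\dots+K[H_{d}]$.

\medskip
\noindent{\bf Proof of part (a).} By Proposition \ref{pro1}, every $g\in G$
satisfies $gV\not\subset W_{\beta(g)}$. Hence $g\in L(H_{i})$ for some $i$. If
$G$ were amenable, Lemma \ref{le1} would give
$$
1=\mean(G)\leq\sum_{i=1}^{d}\mean(L(H_{i}))\leq\sum_{i=1}^{d}\eps(H_{i})<1 .
$$
This is impossible.\hfill $\Box$

\medskip
\noindent{\bf Proof of part (b).} Choose $0<\delta<1/2$ and symmetric finitely
supported probability measures $\mu_{i}$ on $H_{i}$ which give mass at most
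$\delta$ to every $H_{i}$-proper subspace. Let $S$ be the union of their supports.

Fix $n\geq 1$. By (\ref{eq1}) there are indices $i_{1},\dots,i_{n}$ with
$H_{i_{1}}\cdots H_{i_{n}}\not\subset A_{n-1}$. Let $h_{1},\dots,h_{n}$ be
independent random elements, where $h_{j}$ has law $\mu_{i_{j}}$. We claim that
\begin{equation}\label{eq2}
{\bf P}(h_{1}\cdots h_{n}\notin A_{n-1})\geq(1-\delta)^{n}
\end{equation}
and that
\begin{equation}\label{eq3}
{\bf P}(h_{1}\cdots h_{n}=g)\leq\delta^{n}\qquad
\text{for every } g\in G\setminus A_{n-1}.
\end{equation}

We prove (\ref{eq2}) one variable at a time, as in the Schwartz--Zippel lemma
[S]. Call $(h_{1},\dots,h_{j})$ {\em good} if
$h_{1}\cdots h_{j}H_{i_{j+1}}\cdots H_{i_{n}}\not\subset A_{n-1}$. The empty
sequence is good. If $(h_{1},\dots,h_{j-1})$ is good, then the subspace
$$
\{u\in A\ :\ h_{1}\cdots h_{j-1}\,u\,H_{i_{j+1}}\cdots H_{i_{n}}\subset A_{n-1}\}
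$$
is $H_{i_{j}}$-proper. So $(h_{1},\dots,h_{j})$ is good with conditional
probability at least $1-\delta$, and (\ref{eq2}) follows.

For (\ref{eq3}) we reveal the variables in the opposite order. Put $y_{n}=g$ and
$y_{j-1}=y_{j}h_{j}^{-1}$. Suppose that $h_{1}\cdots h_{n}=g$. Then
$y_{j}=h_{1}\cdots h_{j}\in A_{j}$ for $0\leq j\leq n$. Moreover
$y_{j}\notin A_{j-1}$ for $j\geq 1$, because $g\notin A_{n-1}$. Now condition on
values of $h_{j+1},\dots,h_{n}$ for which $y_{j}\notin A_{j-1}$. The subspace
$y_{j}^{-1}A_{j-1}$ does not contain $1$, so it is $H_{i_{j}}$-proper. Since
$\mu_{i_{j}}$ is symmetric, the event $y_{j-1}\in A_{j-1}$ has conditional
probability at most $\delta$. Multiplying these bounds for $j=n,\dots,1$ gives
(\ref{eq3}).

By (\ref{eq2}) and (\ref{eq3}), $|S^{n}|\geq((1-\delta)/\delta)^{n}$ for all
$n$. Thus the group generated by $S$ has exponential growth.\hfill $\Box$

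\section{Proof of Theorem 1.3.}

When $K[H]$ is finite-dimensional, we regard $H$ as a subgroup of $GL(K[H])$ by
left multiplication and give it the induced Zariski topology.

\begin{Lm}\label{le2}
If $K[H]$ is finite-dimensional and $H$ is irreducible, then $\eps(H)=0$.
\end{Lm}
{\bf Proof.} Let $k=\dim K[H]$. If $W$ is $H$-proper, then $H\cap W$ and
$(H\cap W)^{-1}$ are proper closed subsets of $H$. By irreducibility, finitely
many such sets cannot cover $H$. So we can choose $h_{1},h_{2},\dots\in H$
successively in such a way that $h_{r}$ is not in the span of any set of at most
$k-1$ earlier terms, and $h_{r}^{-1}$ is not in the span of any set of at most
$k-1$ of their inverses. Then any $k$ terms form a basis of $K[H]$, and so do
their inverses. Consequently the symmetric measure
$$
\frac{1}{2r}\sum_{j=1}^{r}\bigl(\delta_{h_{j}}+\delta_{h_{j}^{-1}}\bigr)
$$
gives mass at most $(k-1)/r$ to each $H$-proper subspace. Let
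$r\to\infty$.\hfill $\Box$

\medskip
We use the following standard fact, see [B]. In characteristic zero, the Zariski
closure over $\overline{K}$ of the cyclic group generated by a neat matrix is
connected. Indeed, it is the product of the closures corresponding to the
semisimple and unipotent parts. The first is a diagonalizable group whose
character group is isomorphic to the group generated by the eigenvalues. This
group is torsion-free, so the closure is a torus. The second is trivial or
isomorphic to the additive group.

Let $G$ be as in Theorem \ref{te2} and put $H_{i}=\langle g_{i}\rangle$. Since
$g_{i}$ is algebraic, $K[H_{i}]$ is finite-dimensional. The group $H_{i}$ is
dense in a connected algebraic group, so it is irreducible, and
$\eps(H_{i})=0$ by Lemma \ref{le2}. As $G$ is amenable, Theorem \ref{te1}(a)
shows that $K[G]$ is finite-dimensional.

Thus $G\subset GL(K[G])$ is a finitely generated linear group with no
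non-abelian free subgroup. By [T] it is virtually solvable. Its Zariski closure
is generated by the connected closures of the $H_{i}$. This closure is therefore
connected and virtually solvable, hence solvable. By the Lie--Kolchin theorem,
$G$ is triangular in some basis of $\overline{K}\otimes K[G]$. If the $g_{i}$
are unipotent, the operators $g_{i}-1$ are strictly triangular in this basis.
Since the left regular representation of $K[G]$ is faithful, the last assertions
of the theorem follow.\hfill $\Box$

\section{Proof of Theorem 1.4.}

Over $\F_{2}$ the relevant subgroups lie exactly on the threshold of Theorem
\ref{te1}. We obtain a strict inequality by using all nonzero elements of a
generating subspace at once.

\begin{Lm}\label{le3}
Let $N$ be a finitely generated nil algebra over a finite field $K$. If $1+N$ is
amenable, then $N$ is finite-dimensional, and hence nilpotent.
\end{Lm}
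{\bf Proof.} Suppose that $N$ is infinite-dimensional, and let $V\subset N$ be a
finite-dimensional generating subspace. Apply Proposition \ref{pro1} to
$A=K\oplus N$, and let $G=1+N$.

For $z\in V\setminus\{0\}$ the set $H_{z}=1+zK[z]$ is a finite subgroup of $G$.
It is also an affine subspace of $A$. An $H_{z}$-proper subspace meets it in the
empty set or in a smaller affine subspace. The uniform measure therefore shows
that $\eps(H_{z})\leq 1/2$.

For $g\in G$ the subspace $U_{g}=\{z\in V:gz\in W_{\beta(g)}\}$ is different
from $V$, by Proposition \ref{pro1}(ii). If $z\in V\setminus U_{g}$, then
$g(1+z)\notin W_{\beta(g)}$, so $g\in L(H_{z})$. Hence
$$
\sum_{z\in V\setminus\{0\}}{\bf 1}_{L(H_{z})}(g)\geq|V|-|U_{g}|\geq\frac{|V|}{2}
\qquad\text{for all } g\in G .
$$
By Lemma \ref{le1} the mean of the left-hand side is at most $(|V|-1)/2$, a
contradiction.\hfill $\Box$

\medskip
\noindent{\bf Proof of part (a).} The adjoint group of a locally nilpotent ring
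is locally nilpotent, hence amenable.

Conversely, suppose that $1+N$ is amenable and $N$ is not locally nilpotent.
Amenability of the adjoint group passes to subrings and quotient rings. So we may
assume that $N$ is generated by $x_{1},\dots,x_{d}$ and is not nilpotent. Each
power $N^{n}$ is finitely generated as an ideal. By Zorn's lemma there is an
ideal which is maximal among those containing no power of $N$. After passing to
the quotient, $N$ is still not nilpotent and every nonzero ideal contains a power
of $N$. In particular, the product of two nonzero ideals is nonzero.

Suppose that $T=\{x\in N:px=0\}$ is nonzero for some prime $p$. Since $(pN)T=0$,
we get $pN=0$. Then $N$ is an $\F_{p}$-algebra, which contradicts Lemma
\ref{le3}. So $N$ is torsion-free and embeds in the unital algebra
$\Q\oplus(\Q\otimes N)$. The unipotent elements $1+x_{i}$ generate an amenable
group. By Theorem \ref{te2} the $x_{i}$ generate a nilpotent algebra, which is
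again a contradiction.\hfill $\Box$

\medskip
\noindent{\bf Proof of part (b).} We may assume that $A$ is generated by
$x_{1},\dots,x_{d}$.

Let first $K$ be infinite. The group $H_{i}=K[x_{i}]^{\times}$ is a nonempty
Zariski open subset of the finite-dimensional space $K[x_{i}]$. So it is
irreducible and spans $K[x_{i}]$. The $H_{i}$ generate an amenable group which
spans $A$. By Lemma \ref{le2} and Theorem \ref{te1}(a), $A$ is
finite-dimensional.

Let now $K$ be finite, and suppose that $A$ is infinite. We use Lewin's theorem
[Le] that a subring of finite index in a finitely generated ring is a finitely
generated ring. In particular, ideals of finite codimension in $A$ are finitely
generated. By Zorn's lemma, $A$ has an infinite quotient in which every nonzero
ideal has finite codimension. Units of this quotient lift to $A$. Indeed, if
$\bar z$ is a unit and $z$ is a preimage, then $K[z]\to K[\bar z]$ is a
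surjection of finite rings, and so is surjective on units. Thus we may assume
that every nonzero ideal of $A$ has finite codimension.

\smallskip
{\em Case 1: $A$ has no idempotents other than $0$ and $1$.} Every $K[z]$ is
then a finite local ring, so every element of $A$ is nilpotent or invertible. A
ring with this property is local, see [La, \S 19]. Its maximal ideal $J$ is nil.
The quotient $A/J$ is an algebraic division algebra over a finite field, so it
is commutative by Jacobson's theorem [La, \S 13]. Being finitely generated, it
is finite. By Lewin's theorem $J$ is a finitely generated nil algebra. By Lemma
\ref{le3} it is finite, and so is $A$, a contradiction.

\smallskip
{\em Case 2: $A$ has an idempotent $e\neq 0,1$.} Put $f=1-e$. The non-unital
algebra generated by $eAf$ and $fAe$ is
$$
I=eAf+fAe+eAfAe+fAeAf,
$$
and it is an ideal of $A$. If $I=0$, then $e$ is central and $A$ is the product
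of two proper quotients, hence finite. So $I\neq 0$. Then $I$ has finite
codimension, and it is an infinite-dimensional finitely generated algebra. Choose
finite-dimensional subspaces $X\subset eAf$ and $Y\subset fAe$ which generate it.
Apply Proposition \ref{pro1} to $A'=K+I$ and $V=X+Y$. The subspaces
$$
B_{1}=X+XYX\subset eAf,\qquad B_{2}=Y+YXY\subset fAe
$$
have square zero. So $H_{i}=1+B_{i}$ are finite subgroups of the amenable group
$G=(A')^{\times}$.

Let $g\in G$ and $m=\beta(g)$. Using parts (i) and (ii) of the proposition three
times, we find $v_{1},v_{2},v_{3}\in X\cup Y$ with
$$
gv_{1}\cdots v_{j}\in W_{m+j}\setminus W_{m+j-1},\qquad j=1,2,3 .
$$
Since $X^{2}=Y^{2}=0$, the $v_{j}$ lie alternately in $X$ and $Y$. Hence $v_{1}$
and $v_{1}v_{2}v_{3}$ belong to the same $B_{i}$. For this $i$ the linear map
$B_{i}\to A'/W_{m}$, $b\mapsto gb$, has rank at least two. It follows that
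$G=L_{1}\cup L_{2}$, where
$$
L_{i}=\Bigl\{g\in G\ :\
\bigl|\{h\in H_{i}:\beta(gh)\leq\beta(g)\}\bigr|\leq\tfrac14|H_{i}|\Bigr\}.
$$

On the other hand, $L_{i}$ contains at most a quarter of each left coset of
$H_{i}$. Indeed, suppose that $L_{i}$ meets such a coset, and choose $g$ in the
intersection with $\beta(g)$ maximal. The whole intersection then lies in
$\{gh:h\in H_{i},\ \beta(gh)\leq\beta(g)\}$. Averaging over right translations
by $H_{i}$, we get $\mean(L_{i})\leq 1/4$ for a right-invariant mean $\mean$ on
$G$. This contradicts $G=L_{1}\cup L_{2}$.\hfill $\Box$

\medskip
\noindent{\bf Proof of part (c).} By part (b), any two elements generate a
finite-dimensional algebra $E$ over the centre. This algebra has no zero
divisors, so it is a division ring. By [Gon], the multiplicative group of a
noncommutative division ring which is finite-dimensional over its centre contains
a non-abelian free subgroup. Since $E^{\times}$ is amenable, $E$ is commutative,
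and the two elements commute.\hfill $\Box$

\end{document}
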